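\documentclass[11pt,twoside,leqno]{amsart}
\usepackage{amssymb,amsmath,times}
\usepackage[T1]{fontenc}
\newcommand{\R}{\mathbb{R}}\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Aut}{{\rm Aut}}\newcommand{\Ric}{{\rm Ric}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Automorphisms of non-flat closed path structures]{
Effective invariant scales and the Lichnerowicz problem
\\
on closed three-dimensional path structures $M^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\begin{center}
\begin{minipage}[t]{11.75cm}
{\scriptsize
\centerline{\bf Table of contents}

{\bf \ref{statement}. Synthetic Statement of the Main Theorem
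\dotfill~\pageref{statement}.}

{\bf \ref{scales}. Explicit Curvatures and Invariant Scales
\dotfill~\pageref{scales}.}

{\bf \ref{half-flat}. Transverse Geometry of the Half-Flat Locus
\dotfill~\pageref{half-flat}.}

{\bf \ref{nonzero}. Effective Construction of a Scale: Nonzero Densities
\dotfill~\pageref{nonzero}.}

{\bf \ref{zero}. Effective Construction of a Scale: Vanishing Densities
\dotfill~\pageref{zero}.}

{\bf \ref{conclusion}. Conclusion and Consequences
\dotfill~\pageref{conclusion}.}

}\end{minipage}
\end{center}

\section{Synthetic Statement of the Main Theorem}
\label{statement}

\begin{Theorem}
\label{main}
Let $M^3$ be a closed connected $\mathcal{C}^\infty$ manifold carrying
a {\em path structure}, that is, two smooth line fields $L_1$, $L_2$
whose sum is a contact distribution; represent it, in local coordinates
$(x,y,p)$, by one graphing function $F(x,y,p)$:
\[
L_1=\R\,D,
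\qquad
D:=\partial_x+p\,\partial_y+F\,\partial_p,
\qquad
L_2=\R\,\partial_p;
\]
introduce its two Cartan curvatures:
\begin{equation}
\label{Tresse}
\aligned
I_1&:=F_{pppp},
\\
I_2&:=D^2F_{pp}-4\,DF_{py}-F_p\,DF_{pp}
+4\,F_pF_{py}-3\,F_yF_{pp}+6\,F_{yy};
\endaligned
\end{equation}
and suppose that $M$ is not flat, namely that $I_1$ or $I_2$ is nonzero
at one point at least. Denote by $\Aut(M)$ the group of smooth
diffeomorphisms preserving $L_1$ and $L_2$.

Then (first assertion) there are a nonempty open set $V\subset M$ and
smooth norms on $L_1|_V$ and $L_2|_V$, all invariant under $\Aut(M)$,
such that the contact form $\pm\theta$ normalized by these norms
satisfies:
\[
\int_V|\theta\wedge d\theta|<\infty.
\]
Moreover (second, main assertion):
\[
\boxed{\ \Aut(M)\ \text{\rm is a compact Lie group}.\ }
\]
In particular, $\Aut(M)$ preserves a Riemannian metric on $M$ and, up
to sign, a contact form on $M$.
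\end{Theorem}

The {\sl Lichnerowicz problem} asks whether a geometry on a closed
manifold must be flat when its automorphism group is {\sl essential},
which here means that no contact form is invariant up to sign. The
answer is yes for conformal Riemannian manifolds (Ferrand~\cite{Ferrand},
Obata~\cite{Obata}), for strongly pseudoconvex CR manifolds
(Webster~\cite{Webster}, Schoen~\cite{Schoen}), and for all parabolic
geometries of rank one (Frances~\cite{Frances1}). D'Ambra and
Gromov~\cite{DG} raised the question in indefinite signature; {\em see}
the survey~\cite{Melnick}. In higher rank there are many
counterexamples (\cite{Frances2, CCM, Erickson}). On the positive
side, Frances and Melnick~\cite{FM} treated real analytic conformal
Lorentzian three-manifolds.

Path structures have rank two. They are the split real form of the
geometry of Levi nondegenerate hypersurfaces $M^3\subset\C^2$
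(\cite{NS}). The closest earlier results are the following. Falbel,
Mion-Mouton and Veloso studied noncompact groups which preserve a
contact form~\cite{FMV1}, and they constructed canonical reductions
near points of nonzero curvature~\cite{FMV2}. Mion-Mouton classified
the partially hyperbolic automorphisms having a smooth invariant
splitting and no wandering point~\cite{MM1}, and he built closed flat
examples with essential flows~\cite{MM2}. Theorem~\ref{main} solves the
Lichnerowicz problem for three-dimensional path structures, with no
assumption of analyticity, of recurrence, or of connectedness of the
group. We know of no earlier proof, even for real analytic structures.

\begin{Corollary}
\label{projective}
Let $\nabla$ be any smooth torsion-free connection on a closed
connected surface. If $\nabla$ is not projectively flat, then its
projective transformations form a compact Lie group, and they all
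preserve one connection projectively equivalent to $\nabla$.
\end{Corollary}

For Levi-Civita connections of Riemannian metrics, the projective
Lichnerowicz problem was treated by Matveev~\cite{Matveev} and
Zeghib~\cite{Zeghib}. No metric is needed in Corollary~\ref{projective}.

\begin{Corollary}
\label{dynamics}
Let $f$ be a smooth diffeomorphism of a closed connected
three-manifold preserving each of two smooth line fields whose sum is
contact. If $\sup_{n\in\Z}\|df^n\|=\infty$, this path structure is
flat. This applies to every partially hyperbolic $f$ whose stable and
unstable bundles are smooth with contact sum, whatever its center
bundle and its nonwandering set may be.
\end{Corollary}

Aghasi, Merker and Sabzevari~\cite{AMS}
express the Cartan curvature of $M^3\subset\C^2$ explicitly through
the jet of one graphing function, in a frame which is not normalized by
the curvature. We use the split counterpart~\eqref{Tresse} of their
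formulas. A formula of this kind remains valid where the curvature
vanishes. It therefore gives estimates which are uniform up to the
frontier of the non-flat set, where the canonical frames degenerate.

In the CR case $I_1$ and $I_2$ are complex conjugate, so that they
vanish together. Normalizing a contact form by the curvature, as
in~\cite{Webster, FT}, then gives an invariant finite volume. The same
classical argument works here if $I_1I_2\not\equiv0$
(Proposition~\ref{both}). The whole difficulty is the {\sl half-flat}
case $I_1I_2\equiv0$, which has no CR analogue. There, the leaves of one
line field carry a transverse projective structure. We construct a
transverse invariant metric of finite area, and we observe that a
plaque has total angle at most $\pi$ for {\em any} such metric. One
exceptional local geometry escapes this construction, and it is
handled by a global argument. The division into cases goes back to
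Liouville~\cite{Liouville}, and to the point classification of cubic
equations ({\em cf.}~\cite{BB}).

\section{Explicit Curvatures and Invariant Scales}
\label{scales}

\subsection{The graphing function}
Let $\pi$ be the projection onto a local leaf space $S$ of $L_2$. By
the contact condition, $m\mapsto\pi_*(L_1|_m)$ is a local
diffeomorphism into $\mathbb{P}TS$. Coordinates $(x,y)$ on $S$ and the
slope $p$ then give the representation of Theorem~\ref{main}. The
leaves of $L_1$ project to the solutions of $y''=F(x,y,y')$.

\subsection{Three classical facts}
Write $G:=\Aut(M)$. Let $B\subset{\rm PGL}_3(\R)$ be the triangular
group, and $B_+$ its unipotent radical.

\smallskip\noindent{\bf (F1)}
(Tresse~\cite{Tresse}, Cartan~\cite{Cartan}; {\em see}~\cite{NS}.) The
functions $I_1$, $I_2$ are the components, in the frame
$(D,\partial_p)$, of smooth $G$-invariant sections of
$L_1^*\otimes(L_2^*)^{3}$ and $(L_1^*)^{3}\otimes L_2^*$ respectively.
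They both vanish identically if and only if $M$ is locally equivalent
to $y''=0$. Exchanging $L_1$ and $L_2$ exchanges these two sections, up
to nonzero constant factors.

\smallskip\noindent{\bf (F2)}
(\cite{CS}, \S\S4.2.3, 5.1, 5.2.11.) There is a canonical principal
$B$-bundle $\mathcal{P}\to M$ with a Cartan connection, and $G$ is the
automorphism group of this Cartan geometry. The quotient
$\mathcal{P}/B_+$ is the bundle of pairs of nonzero vectors
$(e_1,e_2)\in L_1\times L_2$. A contact form given up to sign on an
open set $V$ determines canonically a section of
$\mathcal{P}\to\mathcal{P}/B_+$ over $V$, its exact Weyl structure.

\smallskip\noindent{\bf (F3)}
(\cite{Kobayashi}, Theorem~I.3.2; \cite{CS}, Theorem~1.5.11.) The group
$G$ is a Lie transformation group. For each $\widehat m\in\mathcal{P}$,
the orbit map $G\to\mathcal{P}$, $g\mapsto g\cdot\widehat m$, is a
closed embedding.

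\subsection{Scales of finite volume}

\begin{Definition}
A {\sl scale} on an open set $V\subset M$ is a pair of smooth norms on
$L_1|_V$ and $L_2|_V$. With unit vectors $e_1$, $e_2$, it determines up
to sign a contact form $\theta$ by $|d\theta(e_1,e_2)|=1$. Its {\sl
volume} is $\int_V|\theta\wedge d\theta|$. We call it {\sl good} if $V$
is nonempty, if $V$ and the norms are $G$-invariant, and if the volume
is finite.
\end{Definition}

\begin{Proposition}
\label{criterion}
If a good scale exists, then $G$ is compact.
\end{Proposition}

\proof
Declare $e_1$, $e_2$ and the Reeb field of $\theta$ to be orthonormal.
This defines a $G$-invariant Riemannian metric on $V$ with volume
density $|\theta\wedge d\theta|$. Fix $m\in V$, and $r>0$ so small that
the closed ball $\overline{B}(m,2r)$ is compact in $V$. The balls
$B(gm,r)$, $g\in G$, all have the same positive volume. Hence there is
a finite maximal family of pairwise disjoint ones, centered at points
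$g_jm$. The orbit $Gm$ lies in the compact subset
$\bigcup_jg_j\overline{B}(m,2r)$ of $V$.

By {\bf (F2)}, the four unit frames $(\pm e_1,\pm e_2)$ lift to a
$G$-invariant four-sheeted covering of $V$ inside $\mathcal{P}$. The
orbit of a point of this covering over $m$ is therefore relatively
compact in $\mathcal{P}$. We conclude by {\bf (F3)}.
\endproof

It remains to find a good scale on every non-flat closed $M$.

\begin{Proposition}
\label{both}
If $I_1I_2\not\equiv0$, a good scale exists.
\end{Proposition}

\proof
On $V:=\{I_1I_2\neq0\}$, define the unit vectors $e_1=aD$ and
$e_2=b\,\partial_p$, with $a,b>0$, by $|I_1|\,ab^3=|I_2|\,a^3b=1$. This
scale is invariant by {\bf (F1)}. We have
$\theta=\pm(ab)^{-1}(dy-p\,dx)$, whence:
\[
|\theta\wedge d\theta|=|I_1I_2|^{1/2}\,|dx\,dy\,dp|.
\]
This density is continuous on the compact manifold $M$.
\endproof

Exchanging $L_1$ and $L_2$ if necessary, we assume until the end of
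Section~\ref{zero} that:
\begin{equation}
\label{standing}
I_1I_2\equiv0
\qquad\text{\rm and}\qquad
I_2\not\equiv0.
\end{equation}

\section{Transverse Geometry of the Half-Flat Locus}
\label{half-flat}

\subsection{Projective surfaces}
We recall standard formulas ({\em see e.g.}~\cite{BDE}). A {\sl
projective structure} on a surface is a class of torsion-free
connections, related by:
\begin{equation}
\label{change}
\widehat\nabla_XY=\nabla_XY+\Upsilon(X)\,Y+\Upsilon(Y)\,X,
\end{equation}
where $\Upsilon$ is a $1$-form. In coordinates, it amounts to the
equation $y''=A_0+A_1p+A_2p^2+A_3p^3$ of its geodesics, with:
\begin{equation}
\label{Christoffel}
A_0=-\Gamma^2_{11},\quad
A_1=\Gamma^1_{11}-2\Gamma^2_{12},\quad
A_2=2\Gamma^1_{12}-\Gamma^2_{22},\quad
A_3=\Gamma^1_{22}.
\end{equation}
Each area form is parallel for exactly one connection of the class.
Such a connection has a symmetric Ricci tensor, and:
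\begin{equation}
\label{curvature}
R(X,Y)Z=\Ric(Y,Z)\,X-\Ric(X,Z)\,Y.
\end{equation}
If $\nabla^0$ preserves $\Omega_0$, the connection $\nabla$ which
preserves $\Omega=\sigma^{-3}\Omega_0$ has $\Upsilon=-d\log\sigma$,
and:
\begin{equation}
\label{Ricci}
\Ric=\Ric^0+\sigma^{-1}\,\nabla^0d\sigma.
\end{equation}
The {\sl Liouville tensor} $\phi$ is the $1$-form with values in
$\Lambda^2T^*$ defined by:
\[
\phi(Z)(X,Y):=(\nabla_X\Ric)(Y,Z)-(\nabla_Y\Ric)(X,Z).
\]
It does not depend on the chosen area form. If
$\phi=(\phi_1\,dx+\phi_2\,dy)\otimes dx\wedge dy$,
then~\eqref{Tresse}, applied to the cubic equation, gives:
\begin{equation}
\label{I2-phi}
I_2=6\,(\phi_1+\phi_2\,p).
\end{equation}

\subsection{Boxes and saturation}
Around each point of $M$, take a centered chart of the form
$S\times P$. Here $S$ is a Euclidean disc in the $(x,y)$-plane, $P$ is
an open interval containing $0$, and $F$ is smooth near the closure of
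$S\times P$. Endow a neighborhood of $\overline{S}$ with the {\sl
auxiliary projective structure}:
\[
A_j(x,y):={\textstyle\frac{1}{j!}}\,\partial_p^jF(x,y,0)
\qquad{\scriptstyle(j\,=\,0,\,1,\,2,\,3)}.
\]
Its coefficients are smooth up to the boundary, whether $F$ is cubic or
not. By Whitehead's theorem~\cite{Whitehead}, if $S$ is small enough,
any two points of $S$ are joined by exactly one geodesic segment in
$S$. The maximal geodesics in $S$, which we call {\sl chords}, then
have bounded Euclidean length and end on $\partial S$. Two distinct
chords meet at most once.

Let $4\varepsilon$ be the radius of $S$, and let $S^0$ be the
concentric disc of radius $\varepsilon$. Choose finitely many {\sl
boxes} $S_i\times P_i$ of this kind such that the $S_i^0\times P_i$
cover $M$. We often omit the index $i$. The letter $C$ denotes
constants which depend only on these boxes.

Consider the nonempty $G$-invariant open set:
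\[
U:=\big\{(I_2,\,\partial_pI_2)\neq(0,0)\big\}\subset M.
\]

\begin{Lemma}
\label{saturation}
In each box, $U=S'\times P$ for an open set $S'\subset S$. Over $S'$
one has $F=A_0+A_1p+A_2p^2+A_3p^3$. The Liouville tensor $\phi$ of the
auxiliary structure is nonzero on $S'$, and it vanishes on
$S\cap\partial S'$.
\end{Lemma}

\proof
The set $\{I_2\neq0\}$ is dense in $U$. So $I_1=0$ on $U$,
by~\eqref{standing}. On $U$, the function $F$ is thus locally cubic in
$p$, and $I_2$ is locally affine in $p$ by~\eqref{I2-phi}. On a
component of $U\cap(\{s\}\times P)$, the function $I_2$ is one fixed
nonzero affine function. By continuity, this component is closed in
$\{s\}\times P$, hence equal to it. This proves the first two claims.

On $S'$, we have $6(\phi_1,\phi_2)=(I_2,\partial_pI_2)|_{p=0}$. Both
sides are continuous on $S$, and $S'$ is exactly the set where the
right-hand side is nonzero. The last claim follows.
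\endproof

\subsection{Natural metrics of finite area}
A change of box, or an element of $G$, is locally on $U$ the
prolongation of a diffeomorphism between open subsets of the $S_i'$.
This diffeomorphism is projective, because a cubic polynomial in $p$ is
determined by its values on an interval. We call {\sl natural} an
object given on open subsets of the $S_i'$ which is invariant, together
with these subsets, under all local projective diffeomorphisms between
the $S_i'$. A natural object defines a $G$-invariant object on an open
subset of $U$.

\begin{Proposition}
\label{area}
Let $\gamma$ be a natural Riemannian metric on open sets
$S_i^\#\subset S_i'$, not all empty. If each $S_i^\#\cap S_i^0$ has
finite $\gamma$-area, then a good scale exists.
\end{Proposition}

\proof
Put $V:=\bigcup_iS_i^\#\times P_i$. Each $S_i^\#\times P_i$ is an open
subset of $\mathbb{P}TS_i^\#$. Give $L_1$ the $\gamma$-norm of its
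projection, and give $L_2$ the norm $|d\vartheta|$, where $\vartheta$
is the $\gamma$-angle in the fibers. By naturality, this is a well
defined $G$-invariant scale on $V$. Its contact form is the unit
conormal of the direction, as on any unit tangent bundle. Hence
$|\theta\wedge d\theta|=dA_\gamma\,|d\vartheta|$.

Each plaque $\{s\}\times P_i$ injects into the projective line
$\mathbb{P}T_sS_i$. Its total angle is therefore at most $\pi$, however
distorted $\gamma$ may be at $s$. Consequently:
\[
\int_V|\theta\wedge d\theta|
\leqslant
\pi\sum_i{\rm Area}_\gamma\big(S_i^\#\cap S_i^0\big)<\infty.
\]
\endproof

\subsection{Two bounded densities}
On $S'$, choose a local area form $\Omega$. Write
$\phi=\alpha\otimes\Omega$, and define a vector field $v$ by
$\iota_v\Omega=\alpha$. It spans $\ker\phi$, and $v\otimes\Omega^2$
does not depend on $\Omega$. Under~\eqref{change}, one has:
\[
(\widehat\nabla_X\phi)(Y)
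=(\nabla_X\phi)(Y)-4\,\Upsilon(X)\,\phi(Y)-\Upsilon(Y)\,\phi(X).
\]
Since $\phi(v)=0$, the following section of $(\Lambda^2T^*)^5$ is
natural:
\[
\nu_5:=(\nabla_v\phi)(v)\otimes\Omega^4.
\]
The expression $(\nabla_v\phi)(X)-4(\nabla_X\phi)(v)$ is also unchanged
under~\eqref{change}. If $\nu_5\equiv0$, it vanishes for $X=v$. In this
case we get a natural section $\nu_2$ of $(\Lambda^2T^*)^2$ by setting:
\begin{equation}
\label{nu2}
(\nabla_v\phi)(X)-4\,(\nabla_X\phi)(v)=:n\,\phi(X),
\qquad
\nu_2:=n\,\Omega^2.
\end{equation}

\begin{Lemma}
\label{bounded}
In each box, $\nu_5$ is bounded on $S'$. If $\nu_5\equiv0$, then
$\nu_2$ is bounded on $S'$.
\end{Lemma}

\proof
Take $\Omega=dx\wedge dy$ and its connection. Then $\phi$ and
$\nabla\phi$ are bounded on $S$, and $|v|=|\phi|$ in the Euclidean
norm. So $|\nu_5|\leqslant|\phi|^2\,|\nabla\phi|$. Evaluating
\eqref{nu2} on a unit vector $X$ with $|\phi(X)|=|\phi|$, we get
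$|n|\leqslant5\,|\nabla\phi|$.
\endproof

\section{Effective Construction of a Scale: Nonzero Densities}
\label{nonzero}

\subsection{The vector field attached to a density}
\label{field}
Suppose that $\omega$ is a natural bounded positive area density on
open sets $S_i^*\subset S_i'$. Write locally $\omega=|\Omega|$, let
$\nabla$ be the connection preserving $\Omega$, and put:
\[
\phi=\alpha\otimes\Omega,
\qquad
\iota_E\Omega=\alpha.
\]
Changing the sign of $\Omega$ changes that of $\alpha$. It changes
neither $\nabla$ nor the nowhere zero vector field $E$, which are thus
natural. We have:
\begin{equation}
\label{nabla-alpha}
(\nabla_X\alpha)(Y)=\Omega(\nabla_XE,Y).
\end{equation}

\begin{Lemma}
\label{line}
If, on a nonempty natural open subset of the $S_i^*$, there is a
natural line field transverse to $E$, then a good scale exists.
\end{Lemma}

\proof
There is a unique metric with area density $\omega$ for which $E$ is a
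unit vector orthogonal to this line field. Apply
Proposition~\ref{area}.
\endproof

\subsection{The case $\nu_5\not\equiv0$}

\begin{Proposition}
\label{case5}
If $\nu_5\not\equiv0$ in some box, a good scale exists.
\end{Proposition}

\proof
Take $\omega:=|\nu_5|^{1/5}$ on $\{\nu_5\neq0\}$. It is bounded by
Lemma~\ref{bounded}. By~\eqref{nabla-alpha}, the condition
$\nu_5\neq0$ reads $\Omega(\nabla_EE,E)\neq0$. So Lemma~\ref{line}
applies to the line field spanned by $\nabla_EE$.
\endproof

\subsection{The case $\nu_5\equiv0$, $\nu_2\not\equiv0$}
Assume now that $\nu_5\equiv0$ in all boxes, and that
$\nu_2\not\equiv0$ in some box. Apply Subsection~\ref{field} to the
bounded density:
\[
\omega:=|\nu_2|^{1/2}
\qquad\text{\rm on}\qquad
S^*:=\{\nu_2\neq0\}\subset S'.
\]

\begin{Lemma}
\label{reduction}
Either a good scale exists, or else on all the $S_i^*$:
\begin{equation}
\label{exceptional}
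\boxed{\ \nabla E=a\,{\rm Id},
\qquad
\Ric=c\,\alpha\otimes\alpha,\ }
\end{equation}
with locally constant $a=\pm\frac15$ and $c=\frac{1}{3a}$.
\end{Lemma}

\proof
We suppose that there is no good scale, and we use Lemma~\ref{line}
four times.

Since $\nu_5=0$, we have $\nabla_EE=aE$ for a function $a$. Let $a'$ be
the other eigenvalue of $\nabla E$. By~\eqref{nabla-alpha}:
\[
(\nabla_E\alpha)(X)=a\,\alpha(X),
\qquad
(\nabla_X\alpha)(E)=-a'\,\alpha(X).
\]
So $n=a+4a'$ in~\eqref{nu2}, while $n=\pm1$ by the choice of $\Omega$.
Where $a\neq a'$, the second eigenline is natural and transverse to
$E$. Hence $a=a'=\pm\frac15$ everywhere, and:
\[
\nabla_XE=a\,X+b\,\alpha(X)\,E
\]
for a function $b$, defined up to sign. Where $Eb\neq0$, the line
$\ker db$ is natural and transverse to $E$. Hence $Eb=0$.

We have $d\alpha=\mathcal{L}_E\Omega=2a\,\Omega$, and also the identity
$\alpha(Y)X-\alpha(X)Y=\Omega(X,Y)E$. They yield:
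\[
R(X,Y)E=(Eb+3ab)\,\Omega(X,Y)\,E=3ab\,\Omega(X,Y)\,E.
\]
Comparison with~\eqref{curvature} for $X=E$ gives
$\Ric(\cdot,E)=3ab\,\alpha$. Where $b\neq0$, the form $\Ric$ is thus
nondegenerate with $E$ as a null vector, and its second null line is
natural. Hence $b=0$, and $\Ric=c\,\alpha\otimes\alpha$ for a natural
function $c$.

Now $\nabla\alpha=a\,\Omega$, and the definition of the Liouville
tensor gives:
\[
\phi=(Ec+3ac)\,\alpha\otimes\Omega.
\]
So $Ec+3ac=1$. Where $Ec\neq0$, the line $\ker dc$ is natural and
transverse to $E$. Hence $3ac=1$.
\endproof

\subsection{The exceptional geometry}
We assume~\eqref{exceptional}. The integral curves of $E$ are then
geodesics. For $s\in S^*$, let $\ell_s$ be the chord through $s$
tangent to $E$.

\begin{Lemma}
\label{puncture}
In every box, $S\setminus S^*$ contains at most one point. If it
contains a point $o$, then every chord through $o$ is tangent to $E$
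away from $o$, and $|E(s)|\leqslant C\,|s-o|$ near $o$.
\end{Lemma}

\proof
Suppose first that $S^*\neq\emptyset$. Let $\nabla^0$ be the auxiliary
connection preserving $\Omega_0=dx\wedge dy$, and write
$\Omega=\sigma^{-3}\Omega_0$ on $S^*$. Since $\omega$ is bounded,
$\sigma$ is bounded below by a positive constant.

Let $s(t)$ be an affinely parametrized $\nabla^0$-geodesic. While it
stays in $S^*$, we have
$\nabla_{\dot s}\dot s=-2(\dot\sigma/\sigma)\,\dot s$. Also
$(\nabla_{\dot s}\alpha)(\dot s)=a\,\Omega(\dot s,\dot s)=0$. Therefore
$\alpha(\dot s)=k\,\sigma^{-2}$ for a constant $k$.
Then~\eqref{Ricci} and~\eqref{exceptional} give:
\begin{equation}
\label{Ermakov}
\ddot\sigma+\Ric^0(\dot s,\dot s)\,\sigma=c\,k^2\,\sigma^{-3},
\qquad
\phi(\dot s)=k\,\sigma^{-5}\,\Omega_0.
\end{equation}
The right-hand side of the first equation is bounded. So $\sigma$ stays
bounded on bounded intervals.

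Suppose that $k\neq0$, and that the geodesic reaches a first point
$s_1\in S\setminus S^*$. By~\eqref{Ermakov}, $\phi(s_1)\neq0$, whence
$s_1\in S'$ by Lemma~\ref{saturation}. As $\nu_2$ is continuous on $S'$
and $|\nu_2|=\sigma^{-6}$, we get $s_1\in S^*$, a contradiction.

Every point of $S$ is joined to $s\in S^*$ by a geodesic. We have thus
shown that:
\[
S\setminus S^*\subset\ell_s
\qquad\text{\rm for every}\ s\in S^*.
\]
Taking a second point of $S^*$ outside $\ell_s$, we see that
$S\setminus S^*$ has at most one point. In particular, $S^*\times P$ is
dense in the box. Any box which meets this one then also has
$S^*\neq\emptyset$. Since $M$ is connected, this holds in all boxes.

Suppose that $S\setminus S^*=\{o\}$. For each $s\neq o$, the chord
through $s$ and $o$ is $\ell_s$. Along these chords $k=0$, so that the
first equation~\eqref{Ermakov} is linear. Its initial data on a small
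geodesic circle around $o$ are bounded. Hence $\sigma$ is bounded near
$o$. As before, this forces $o\notin S'$, so that $\phi(o)=0$. Finally
$|E|=\sigma^6|\phi|\leqslant C\,|s-o|$.
\endproof

\begin{Proposition}
\label{case2}
If $\nu_5\equiv0$ in all boxes and $\nu_2\not\equiv0$ in some box, a
good scale exists.
\end{Proposition}

\proof
By Lemma~\ref{reduction}, we may assume~\eqref{exceptional}. Put
$U^*:=\bigcup_iS_i^*\times P_i$, and consider the closed subset of
$U^*$:
\[
\Sigma:=\big\{m\in U^*\colon\ \pi_*(L_1|_m)=\R\,E\big\}.
\]
In each box, $\Sigma$ is the graph of the slope of $E$ over an open
subset of $S^*$. So it is a smooth surface. The field $E$ and the
density $\omega$ lift to it, and $\int_\Sigma\omega<\infty$.

We claim that the lift $\widetilde E$ is complete. It is tangent to
$L_1$, because the integral curves of $E$ are geodesics. It is bounded,
because $E$ is bounded on each $S_i^0\cap S_i^*$ by
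Lemma~\ref{puncture}. An integral curve with finite lifetime would thus
converge to a point of $M\setminus U^*$. Such a point lies over a
puncture $o$, and the bound $|E|\leqslant C\,|s-o|$ forbids reaching
$o$ in finite time. This proves the claim.

The flow of $\widetilde E$ preserves each component of $\Sigma$. It
multiplies $\omega$ there by $e^{2at}$, with $a\neq0$. A nonempty
component would have finite positive area, which is impossible. So
$\Sigma=\emptyset$.

If some box had a puncture $o$, the chord through $o$ with slope $0$
would provide points of $\Sigma$. So $U^*=M$. Since $\Sigma$ is empty,
$|\alpha\circ\pi_*|$ is a smooth invariant norm on $L_1$ over all of
$M$, and $I_2$ vanishes nowhere by~\eqref{I2-phi}. This norm and the
section $I_2$ of $(L_1^*)^3\otimes L_2^*$ determine an invariant norm
on $L_2$. We have obtained an invariant scale on the compact manifold
$M$.
\endproof

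\section{Effective Construction of a Scale: Vanishing Densities}
\label{zero}

There remains the case $\nu_5\equiv\nu_2\equiv0$ in all boxes. The
natural area density that we shall find need not be bounded, but it
will be integrable.

\subsection{Adapted coordinates}
Near any point of $S'$, take a first integral $x$ of $\ker\phi$. By a
quadrature, complete it to coordinates such that:
\[
\phi=dx\otimes dx\wedge dy.
\]
We call such coordinates {\sl adapted}. In this section, $(x,y)$ and
the $A_j$ always refer to adapted coordinates, while lengths and areas
refer to the Euclidean structure of the box. Two adapted systems are
related by:
\begin{equation}
\label{transition}
x=\xi(X),
\qquad
y=\xi'(X)^{-2}\,Y+\eta(X).
\end{equation}

With $\Omega=dx\wedge dy$ we have $v=-\partial_y$. For any connection
of the class:
\[
\aligned
(\nabla_{\partial_y}\phi)(\partial_y)&=-\Gamma^1_{22}\,\Omega,
\qquad
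(\nabla_{\partial_x}\phi)(\partial_y)=-\Gamma^1_{12}\,\Omega,
\\
(\nabla_{\partial_y}\phi)(\partial_x)
&=-\big(2\Gamma^1_{12}+\Gamma^2_{22}\big)\,\Omega.
\endaligned
\]
By~\eqref{Christoffel}, we get $\nu_5=-A_3\,\Omega^5$, and then
$\nu_2=-A_2\,\Omega^2$. So the geodesic equation reduces to
$y''=A_0+A_1p$. Formulas~\eqref{Tresse} and~\eqref{I2-phi} now read:
\begin{equation}
\label{six}
6=6\,A_{0,yy}-4\,A_{1,xy}+4\,A_1A_{1,y}+2\,A_{1,yy}\,p.
\end{equation}
In particular, $w:=A_{1,y}$ depends only on $x$. Substituting
\eqref{transition} in the equation, one finds:
\begin{equation}
\label{A1}
\widetilde A_1=\xi'A_1+5\,\xi''/\xi',
\qquad
\widetilde w=w/\xi'.
\end{equation}

\subsection{A natural metric}
Call a point of $S'$ {\sl regular} if $w\neq0$ at this point, or if
$w\equiv0$ near it. The regular points form a natural dense open subset
of $S'$. It is a union of leaves of $\ker\phi$, since $w$ depends only
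on $x$.

\begin{Lemma}
\label{distinguished}
Near a regular point, there are adapted coordinates, called {\em
distinguished}, in which the geodesic equation is respectively:
\[
y''=A_0(x,y)+y\,p
\qquad\text{\rm or}\qquad
y''={\textstyle\frac12}\,y^2+g(x).
\]
Two distinguished systems are related by $x=\tau X+x_0$,
$y=\tau^{-2}Y$, with constants $\tau\neq0$ and $x_0$.
\end{Lemma}

\proof
Suppose that $w\neq0$. By~\eqref{A1}, solving $\xi'=w(\xi)$ gives
$\widetilde w=1$, and then a choice of $\eta$ gives
$\widetilde A_1=Y$. A change which preserves this form has $\xi'=1$ and
$\eta=0$.

Suppose that $w\equiv0$. Solving $\xi'A_1(\xi)+5\xi''/\xi'=0$ gives
$\widetilde A_1=0$, and only affine maps $\xi$ preserve this condition.
Then $A_{0,yy}=1$ by~\eqref{six}. Exactly one choice of $\eta$ removes
the term of $A_0$ which is linear in $y$.
\endproof

Let $S^\#$ be the set of regular points where $y\neq0$ in distinguished
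coordinates. It is open and dense in $S'$. By
Lemma~\ref{distinguished}, it carries the natural metric:
\begin{equation}
\label{metric}
\boxed{\ \gamma:=|y|\,dx^2+\frac{dy^2}{y^2},
\qquad
dA_\gamma=|y|^{-1/2}\,|dx\,dy|.\ }
\end{equation}

\subsection{Estimates along the leaves}
The leaves $\{x={\rm const}\}$ of $\ker\phi$ are geodesics, since
$A_3=0$. Parametrize a chord by Euclidean arc length $t$. The Euclidean
curvature of a geodesic is a smooth function of its point and of its
direction. Hence the normal component of any variation of the chord
through geodesics solves a linear equation:
\begin{equation}
\label{Jacobi}
\ddot J+b_1(t)\,\dot J+b_0(t)\,J=0,
\qquad
|b_0|+|b_1|\leqslant C,
\end{equation}
where $C$ does not depend on the chord.

\begin{Lemma}
\label{Riccati}
Let $J\not\equiv0$ solve~\eqref{Jacobi}. Let $d(t)$ be the distance
from $t$ to the set formed by the zeros of $J$ and the two ends of the
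chord. Then $|\dot J/J|\leqslant C+2/d(t)$.
\end{Lemma}

\proof
The function $u:=J/\dot J$ satisfies $\dot u=1+b_1u+b_0u^2$. There is a
uniform $\delta>0$ such that $\dot u\geqslant\frac12$ whenever
$|u|\leqslant\delta$. If $|u(t)|\leqslant\delta$, move forward when
$u(t)<0$ and backward when $u(t)>0$. Within time $2|u(t)|$, one meets a
zero of $u$ or an end of the chord. So $d(t)\leqslant2|u(t)|$.
\endproof

In adapted coordinates, the geodesics close to a leaf are graphs
$x=x(y)$ which satisfy $x''=-A_1x'^2-A_0x'^3$. The linearized equation
along the leaf is $\delta x''=0$. Consequently, if $J_0$ denotes the
Euclidean normal component of $\partial_x$, both $J_0$ and $J_1:=yJ_0$
solve~\eqref{Jacobi}. Their Wronskian is $W=J_0^2\,\dot y$. Evaluating
$\phi=dx\otimes dx\wedge dy$ on a Euclidean orthonormal frame, we get:
\begin{equation}
\label{phi-J}
|\phi|=\frac{|\dot y|}{J_0^2}=\frac{|W|}{J_0^4}.
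\end{equation}

\begin{Lemma}
\label{chords}
Each leaf of $\ker\phi$ in $S'$ is an entire chord of $S$.
\end{Lemma}

\proof
By~\eqref{transition}, a change of adapted coordinates multiplies $J_0$
by a constant along the leaf. So $J_0$ continues as a nowhere zero
solution of~\eqref{Jacobi} on the whole leaf. Then $|W|=|\phi|J_0^4$
continues as a positive solution of $\dot W=-b_1W$. On a bounded
interval, $|J_0|$ is bounded above and $|W|$ is bounded below.
By~\eqref{phi-J}, $\phi$ does not tend to zero at an end of the leaf.
By Lemma~\ref{saturation}, no end lies in $S$.
\endproof

\subsection{Finiteness of the area}

\begin{Proposition}
\label{case0}
If $\nu_5\equiv\nu_2\equiv0$ in all boxes, a good scale exists.
\end{Proposition}

\proof
By Proposition~\ref{area}, it suffices to bound the $\gamma$-area of
$S^\#\cap S^0$. Write $dA_\gamma=f\,dA$, where $dA$ is the Euclidean
area, and set $f:=0$ on $S'\setminus S^\#$.

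Consider a regular leaf. By Lemma~\ref{distinguished}, the
distinguished coordinate $y$ is defined along it up to a constant
factor. So $J_0$ and $J_1=yJ_0$ continue along the entire chord. The
solution $J_0$ has no zero. The solution $J_1$ has at most one zero
$t_0$, because $y$ is strictly monotone. By~\eqref{metric}
and~\eqref{phi-J}:
\[
f=\frac{|\dot y|}{|y|^{1/2}\,|J_0|}
=|\phi|^{1/2}\,\bigg|\frac{\dot y}{y}\bigg|^{1/2}
=|\phi|^{1/2}\,
\bigg|\frac{\dot J_1}{J_1}-\frac{\dot J_0}{J_0}\bigg|^{1/2}.
\]
The tensor $\phi$ is bounded on $S$. On the part of the chord lying at
distance at least $\varepsilon$ from $\partial S$,
Lemma~\ref{Riccati} therefore gives:
\begin{equation}
\label{f-bound}
f\leqslant C\,\big(1+|t-t_0|^{-1/2}\big),
\end{equation}
the last term being absent when $J_1$ has no zero. On the same part of
any leaf, regular or not, it gives $|\dot J_0/J_0|\leqslant C$.

The area form of the box orients $\ker\phi$. Let $\psi_t$ be the flow
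of the positive Euclidean unit vector field tangent to $\ker\phi$. Let
$S^1$ be the disc of radius $2\varepsilon$ concentric with $S$. By
Lemma~\ref{chords}, $\psi_t$ is defined on $S'\cap S^1$ for
$|t|\leqslant\varepsilon$, and its trajectories stay at distance at
least $\varepsilon$ from $\partial S$. Its image contains $S'\cap S^0$.
Its Jacobian is $J_0(t)/J_0(0)$, which is at most $C$. Hence:
\[
\int_{S'\cap S^0}f\,dA
\leqslant
C\int_{S'\cap S^1}f\circ\psi_t\,dA
\qquad{\scriptstyle(|t|\,\leqslant\,\varepsilon)}.
\]
Average this inequality over $t$. By Tonelli's theorem
and~\eqref{f-bound}:
\[
\int_{S'\cap S^0}f\,dA
\leqslant
\frac{C}{2\varepsilon}
\int_{S'\cap S^1}
\bigg(\int_{-\varepsilon}^{\varepsilon}f(\psi_t(s))\,dt\bigg)\,dA(s)
<\infty.
\]
\endproof

\section{Conclusion and Consequences}
\label{conclusion}

\subsection{Proof of Theorem~\ref{main}}
If $I_1I_2\not\equiv0$, Proposition~\ref{both} gives a good scale.
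Otherwise we may assume~\eqref{standing}, and
Propositions~\ref{case5}, \ref{case2} and~\ref{case0} exhaust all
possibilities. This proves the first assertion. The second follows from
Proposition~\ref{criterion}. Finally, average over the compact group
$G$ a Riemannian metric on $M$ and a norm on the line bundle
$TM/(L_1\oplus L_2)$. The averaged norm is an invariant contact form,
defined up to sign.
\qed

\subsection{Proof of Corollary~\ref{projective}}
Let $N$ be the surface. On the closed manifold $M=\mathbb{P}TN$, let
$L_1$ be tangent to the lifted geodesics and $L_2$ be tangent to the
fibers. The automorphisms of $M$ are exactly the lifts of the
projective transformations of $N$. A projective structure is flat if
and only if $\phi\equiv0$, so $M$ is not flat, by~\eqref{I2-phi}. The
projective group is therefore compact, and it preserves an area density
on $N$. It then preserves the unique connection of the class for which
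this density is parallel.
\qed

\subsection{Proof of Corollary~\ref{dynamics}}
If the structure were not flat, $f$ would be an isometry of a
Riemannian metric, and the $\|df^n\|$ would be bounded.
\qed

\subsection{Sharpness}
The alternative ``flat, or compact group'' cannot be improved in any of
the following three ways.

\smallskip\noindent$\bullet$
One cannot replace ``flat'' by ``isomorphic to the flag manifold of
$\R^3$'', as one can replace it by ``isomorphic to the sphere'' in the
CR case. The geodesic flow of a closed hyperbolic surface preserves the
flat path structure formed by its strong stable and strong unstable
lines. Essential examples are given in~\cite{MM2}. Classifying the flat
closed examples is a separate problem, which we do not address.

\smallskip\noindent$\bullet$
One cannot omit the closedness of $M$. On $\R^3$, the function $F=y^2$
has $I_2=12$. It admits the automorphisms
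$(x,y,p)\mapsto(\tau x,\tau^{-2}y,\tau^{-3}p)$, which fix the origin
and multiply every contact form at this point by $\tau^{-2}$.

\smallskip\noindent$\bullet$
One cannot extend the statement to all parabolic geometries, in view of
the closed non-flat essential examples of~\cite{Frances2, CCM,
Erickson}.

\end{document}
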